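# Asymptotic Enumeration and Typical Structure of Totally Unimodular Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first-order asymptotics of the number of totally unimodular $m\times n$ matrices when $m$ and $n$ have the same order. In the square case, this number is $((2+o(1))n/(e\log n))^{4n}$, which is far more than the number of network matrices. We also show that almost every totally unimodular matrix of such a shape is the 3-sum of one network matrix and one transposed network matrix, and that its rank is asymptotically normal and close to $2(m+n)/\log(m+n)$. The proofs combine Seymour's decomposition theorem with a weighted count of graphs near the connectivity threshold.

## 1. Introduction and Results

A real matrix is *totally unimodular* if every square submatrix has determinant $0$ or $\pm1$. Since the work of Hoffman and Kruskal [7], these matrices have been a basic source of integral polyhedra in combinatorial optimization; see [12]. In this paper, we find their asymptotic number and describe a typical one.

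The main examples are the *network matrices*. Their rows are indexed by the edges of an oriented tree, and each column is the signed incidence vector of a (possibly empty) path in this tree. Seymour [13] proved that all totally unimodular matrices can be assembled from network matrices, their transposes and one sporadic example by means of 1-, 2- and 3-sums.

Denote by $\mathrm{TU}_{m,n}$ the number of totally unimodular $m\times n$ matrices. Much less is known about this number than about the structure of an individual matrix. Heller [6] showed that such a matrix has at most $m^2+m+1$ distinct columns, and it is not hard to deduce from Seymour's theorem that $\log \mathrm{TU}_{n,n}$ has order $n\log n$. There are also logarithmic estimates for minor-closed classes of matroids [11] and precise results for graphs with labeled edges [3]. However, we know of no earlier asymptotic formula for $\mathrm{TU}_{n,n}$, or even for its logarithm.

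**Theorem 1.** *Let $d>0$ be defined by $d(d+2)e^{d+1}=2n$. Then, as $n\to\infty$,*
$$\mathrm{TU}_{n,n}\sim\frac{e^2n^2}{3d^3}\,(2n)^{2n}\exp\left(\frac{2nd(d+1)}{d+2}-d^2-2d\right).$$
*In particular, $\mathrm{TU}_{n,n}=\big((2+o(1))n/(e\log n)\big)^{4n}$.*

This is a special case of a result for rectangular matrices. Throughout, we put $N=m+n$ and $L=\log N$, and we let $N\to\infty$ with $m/n$ bounded away from $0$ and $\infty$. We will see that, for large $N$, there is exactly one pair of positive reals $\xi,\eta$ with $\xi+\eta\le\min(m,n)/2$ and
$$e^{d_1+1}=\frac{\eta}{d_2},\qquad e^{d_2+1}=\frac{\xi}{d_1},\qquad\text{where}\quad d_1=\frac{2(n-\eta)}{\xi},\quad d_2=\frac{2(m-\xi)}{\eta}.\tag{1}$$
It satisfies $\xi\sim2n/L$ and $\eta\sim 2m/L$. Set
$$\kappa_1=\exp\left(-\frac{\xi d_2(d_1+3)}{2\eta}\right),\qquad \kappa_2=\exp\left(-\frac{\eta d_1(d_2+3)}{2\xi}\right).$$

**Theorem 2.** *We have*
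$$\mathrm{TU}_{m,n}\sim\frac{e^2mn}{3L^3}\,\kappa_1\kappa_2\,(2m)^m(2n)^n\exp\left((m-\xi)(d_1+1)+(n-\eta)(d_2+1)+\frac{d_1+d_2}{2}\right).$$

**Remark 1.**

(a) There are at most $n^{3n}e^{O(n)}$ network matrices of size $n\times n$; see (2) and (3). So, they form a superexponentially small part of the class.

(b) The number of totally unimodular $n\times n$ matrices with entries in $\{0,1\}$ is $(n/\log n)^{4n}e^{O(n)}$. For the lower bound, take an even $k\sim n/\log n$ and the matrices $\mathrm{diag}(A,B^T)$, where $A$ and $B$ are $k\times(n-k)$ incidence matrices of bipartite multigraphs with two fixed classes of size $k/2$. There are $(k^2/4)^{2(n-k)}$ of them.

Our proof also shows what the decomposition of a random matrix looks like.

**Theorem 3.** *Let $A$ be a uniformly random totally unimodular $m\times n$ matrix. With probability tending to $1$, neither $A$ nor $A^T$ is a network matrix, the matroid of $[I\,|\,A]$ is a 3-sum of a graphic and a cographic matroid, and the rows and columns can be permuted so that*
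$$A=\begin{pmatrix}A_1&D\\0&A_2\end{pmatrix}.$$
*Here, $A_1$ and $A_2^T$ are network matrices and $D$ is a $k\times\ell$ matrix of rank $2$. The decomposition can be chosen so that $(k-\xi)L/\sqrt{2n}$ and $(\ell-\eta)L/\sqrt{2m}$ converge jointly to independent standard normal variables.*

**Corollary 1.** *The rank of $A$ satisfies*
$$\frac{\operatorname{rk}A-\xi-\eta}{\sqrt{2N}/L}\stackrel{d}{\longrightarrow}\mathcal N(0,1).$$
*In particular, almost every totally unimodular $n\times n$ matrix has rank $(4+o(1))n/\log n$.*

For tree-like structures whose blocks grow factorially, one large block usually dominates; see Bender and Richmond [1]. Fuchs, Yu and Zhang [5] counted galled networks by matching an upper bound over all decompositions with the contribution of one dominant type of decomposition, and we use the same scheme. In our case, there are two large blocks. Moreover, a typical block has $e^{\Theta(L^2)}$ graph representations, which accounts for the factors $\kappa_1$ and $\kappa_2$.

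Section 2 puts Seymour's theorem into the form we need. Section 3 gives bounds which exclude most decompositions, and Section 4 counts the two large blocks. Theorems 1 and 2 are proved in Section 5, and Theorem 3 and its corollary in Section 6. Section 7 lists some open questions.

## 2. The Decomposition of Regular Matroids

We follow [10] for matroid terminology. Let $E$ be the set of *lines* (rows and columns) of a $0/1$ matrix $A$, and let $R$ be the set of rows. Denote by $M[A]$ the binary matroid on $E$ represented by $[I\,|\,A]$. Call $A$ *signable* if it is the support of a totally unimodular matrix.

The map $A\mapsto M[A]$ is a bijection from signable matrices to regular matroids on $E$ with basis $R$. By Camion's theorem [4], a totally unimodular signing is unique up to multiplying lines by $-1$. Hence,
$$\mathrm{TU}_{m,n}=\sum_{A\text{ signable}}2^{N-c(A)},\tag{2}$$
where $c(A)$ is the number of components of $M[A]$. The signings are network matrices if and only if $M[A]$ is graphic.

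We view a binary matroid $M$ as a family of vectors over $\mathbb F_2$. For $X\subseteq E$, put
$$Z(X)=\langle X\rangle\cap\langle E\setminus X\rangle,\qquad\lambda(X)=\dim Z(X).$$
The function $\lambda$ is submodular and invariant under complementation and duality. For a family $P$ and a subspace $Z$, let $P+Z$ be $P$ with the nonzero vectors of $Z$ adjoined as new elements. We call $X$ a *side* if $\lambda(X)\le2$ and $M+Z(X)$ is regular. Its *block* is $M_X=X+Z(X)$.

We will use the following known facts; see [10].

* **(F1)** If $Z=\langle P\rangle\cap\langle Q\rangle$ has dimension at most $2$, and $P+Z$ and $Q+Z$ are regular, then so is $(P\cup Q)+Z$ (Brylawski [2]).
* **(F2)** Every matroid is built by direct sums and 2-sums from 3-connected parts which are isomorphic to minors of it. These sums preserve being graphic, cographic or regular. In a regular matroid, every $X$ with $\lambda(X)\le1$ is a side. A regular matroid with at most eight elements is graphic and cographic.
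* **(F3)** A 3-connected regular matroid is graphic, is cographic, is the ten-element matroid $R_{10}$, or is a 3-sum of two regular matroids each of which contributes at least six elements (Seymour [13]).
* **(F4)** A loopless 3-connected multigraph is determined by its cycle matroid up to the names of its vertices (Whitney).

**Lemma 1.** *A regular matroid $M$ with more than $55$ elements is graphic, is cographic, or has a side $X$ with $|X|,|E\setminus X|\ge6$.*

*Proof.* Suppose that $M$ is neither graphic nor cographic. Then, one part in (F2) is not graphic and one is not cographic. If these parts differ, they are separated by a partition of $E$ with $\lambda\le1$ and at least eight elements in each class.

Otherwise, a single part $M_0$ is neither graphic nor cographic. We obtain $M$ from $M_0$ by replacing some elements by branches, attached by 2-sums, and adding a direct summand. If $M_0=R_{10}$, one of the at most eleven attached sets has at least six elements, and this set is the required side. If not, (F3) and (F1) give a suitable side $X_0$ of $M_0$. Replacing its elements by their branches gives a set $X$ with $Z(X)=Z(X_0)$. The matroid $M+Z(X)$ arises from $M_0+Z(X_0)$ by the same sums and is thus regular. ∎

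A *terminal graph* is a connected multigraph $G$ with labeled edges and vertices $1,\dots,v$, of which the first $t\in\{1,2,3\}$ form the set $T$ of *terminals*. We define two extensions of $G$.

* For $t=3$, the graph $G^{\triangle}$ has new edges $\delta_1=23$, $\delta_2=13$, $\delta_3=12$. The graph $G^{\mathsf Y}$ has a new vertex joined to each terminal $i$ by an edge $\delta_i$.
* For $t=2$, both extensions add one edge between the terminals. For $t=1$, both equal $G$.

The set of new edges is denoted by $\Delta$. A side is *minimal* if it is inclusion-minimal among the sides with at least five elements.

**Lemma 2.** *Let $X$ be a minimal side of a regular matroid $M$ with basis $R$, and let $|X|>55$. Then $M/(E\setminus X)$ is connected. Moreover, for a terminal graph $G$ with edge set $X$ and $t=\lambda(X)+1$, we have*
$$M_X=M(G^{\triangle})\qquad\text{or}\qquad M_X=M^*(G^{\mathsf Y}).$$
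*The set $X\cap R$ in the first case, and $X\setminus R$ in the second, forms a spanning forest of $G$ with a terminal in every component.*

*Proof.* If $U$ is a union of components of $M/(E\setminus X)$, then $Z(U)\subseteq Z(X)$, so $U$ is a side. If the contraction were disconnected, we could choose such a $U\ne X$ with $|U|\ge5$. This proves the first claim.

Suppose that $M_X$ is neither graphic nor cographic. By Lemma 1, it has complementary sides $U,U'$ with at least six elements each. Put $Z'=\langle U\rangle\cap\langle U'\rangle$. We may assume that $U'$ contains at least half of the adjoined elements, so that it spans $Z(X)$. Then $U\cap X$ is a proper subset of $X$ with at least five elements, and $Z(U\cap X)\subseteq Z'$ in $M$. Also, $M+Z'$ is regular, by (F1) with $P=X+Z'$ and $Q=E\setminus X$. This contradicts minimality.

Now write $M_X=M(H)$ or $M_X=M^*(H)$ with $H$ connected, and let $\Delta$ be the set of adjoined elements. They are nonzero and spanned by $X$. This gives the stated form in the graphic case, and also in the cographic case if $t\le2$. In the cographic case with $t=3$, the set $\Delta$ is a bond of $H$ which contains no cycle. Since $M^*(H\setminus\Delta)=M/(E\setminus X)$ is connected, one shore of this bond is a single vertex without loops, and it has three distinct neighbors.

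Finally, in the graphic case, $X\cap R$ is independent in $M|X=M(G)$ and spanning in $M/(E\setminus X)=M(G/T)$, where $G/T$ is $G$ with its terminals identified. In the cographic case, the same holds for $M^*$ and its basis $E\setminus R$. ∎

## 3. Bounds from Splitting

Let $i!\,j!\,r(i,j)$ be the number of signable $i\times j$ matrices. In general, the *normalized number* of objects on $i$ given rows and $j$ given columns is their number divided by $i!j!$. When we sum over all partitions of the lines into parts of given shapes, normalized numbers multiply. Put
$$\beta(v,p)=\frac{e^v(v^2/2)^p}{p!},\qquad\beta(0,0)=1.$$
There are at most $(i+1)^{i-1}\le e^ii!$ trees with $i$ labeled edges, and each has $\binom{i+1}2+1$ paths. Thus, the normalized numbers of graphic and cographic matrices are at most
$$\beta(i+2,j)\qquad\text{and}\qquad\beta(j+2,i).\tag{3}$$
Choosing the terminals as well, we see that the blocks of Lemma 2 with $k\le N$ forest edges and $p$ further edges have normalized number at most $N^{O(1)}\beta(k+3,p)$.

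The *trace* of $M$ on $X$ is the pair $(M|X,\,M/(E\setminus X))$. It determines $\lambda(U)$ for every $U\subseteq X$. For a side, it equals $(M_X\setminus\Delta,M_X/\Delta)$.

**Lemma 3.** *(i) Given a partition of $E$ into at most three sets, and a trace with $\lambda\le4$ on each, there are $O(1)$ binary matroids with these traces.*

*(ii) The trace of $M[A]$ on $X$ is also the trace of a submatrix formed by $X$ and $\lambda(X)$ further lines.*

*Proof.* (i) The cycle space of $M$ contains the direct sum of the cycle spaces of the restrictions, and it is contained in the direct sum of those of the contractions. The dimensions of these two sums differ by at most $12$.

(ii) Write $A$ in blocks $A_{11},A_{12},A_{21},A_{22}$, where $A_{11}$ is formed by the lines in $X$. The cycles of $M|X$ are the vectors $(A_{11}y,y)$ with $A_{21}y=0$. Those of $M/(E\setminus X)$ are the vectors $(A_{11}y+u,y)$ with $u$ in the column space of $A_{12}$. Hence $\lambda(X)=\operatorname{rk}A_{12}+\operatorname{rk}A_{21}$, and it suffices to keep a column basis of $A_{12}$ and a row basis of $A_{21}$. ∎

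In particular, the normalized number $\tilde r(i,j)$ of traces of signable matrices with $\lambda\le4$ satisfies
$$\tilde r(i,j)\le(i+j+4)^4\sum_{a+b\le4}r(i+a,j+b).\tag{4}$$

**Lemma 4.** *There is a constant $K_0$ such that $r(i,j)$ and $\tilde r(i,j)$ are $O((K_0s)^s)$, where $s=i+j$.*

*Proof.* By (4), it suffices to prove $r(i,j)\le C^{s-5}s!$ for $s\ge6$ and a large constant $C$. This is clear for $s\le55$. For larger $s$, Lemmas 1 and 3, (3) and induction give
$$r(i,j)\le e^{O(s)}s!+O(C^{s-6})\sum_{6\le u\le s/2}u^3s^2(u+2)!\,(s-u+2)!,$$
where $u$ is the size of the smaller side and the implied constants do not depend on $C$. The terms of the sum are $O\big(s!\,u^5s^4/\binom su\big)$, so the sum is $O(s!)$. This completes the induction. ∎

Put $N_0=N^{3/4}$. A signable matrix is *reduced* if it has no set $X$ with $\lambda(X)\le2$ and $5\le|X|\le N_0$. Let $r^*(i,j)$ be the normalized number of reduced matrices.

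**Lemma 5.** *There is a constant $K\ge K_0$ such that, for $i+j\le N$,*
$$r(i,j)\le\sum_{a,b\ge0}(KN_0)^{a+b}\,r^*(i-a,j-b).$$

*Proof.* Suppose that a set $X$ as above exists. By Lemma 3(ii), the trace on $E\setminus X$ comes from a submatrix which omits $a$ rows and $b$ columns, where $u=a+b=|X|-\lambda(X)\ge3$. Lemmas 3 and 4 yield, for a constant $C$,
$$r(i,j)\le r^*(i,j)+\sum_{3\le u=a+b\le N_0}N^2(Cu)^u\,r(i-a,j-b).$$
In this range, $uN^{2/u}=O(N_0)$, as one sees by treating $u\le L$ and $u>L$ separately. Now iterate, and note that $(a,b)$ is an ordered sum of nonzero pairs in at most $4^{a+b}$ ways. ∎

A *pattern* $\tau$ consists of a pair $(a,b)$ of nonnegative integers, a list of *graphic pieces* $(v_i,p_i)$ and a list of *cographic pieces* $(w_j,q_j)$. Each piece is a pair of nonnegative integers with positive first entry and sum greater than $N_0$. The *shape* and *weight* of $\tau$ are
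$$\Big(a+\sum v_i+\sum q_j,\ \ b+\sum p_i+\sum w_j\Big),\qquad \Omega(\tau)=(KN_0)^{a+b}\prod_i\beta(v_i,p_i)\prod_j\beta(w_j,q_j).$$

**Lemma 6.** *For $i+j\le N$, there is a pattern $\tau$ of shape $(i,j)+O(N^{1/4})$ with $r(i,j)\le N^{O(N^{1/4})}\Omega(\tau)$.*

*Proof.* Apply Lemma 5 and keep the largest term, at the cost of a factor $N^{O(1)}$. If at most four lines remain, add them to $(a,b)$. Otherwise, more than $N_0$ lines remain, because $\lambda(E)=0$. By Lemma 1, the reduced matrix is graphic, is cographic, or has two complementary sides larger than $N_0$.

Keep the largest of these three contributions. The first two give a piece by (3). By Lemma 3, the third is at most $N^{O(1)}r(i_1,j_1)r(i_2,j_2)$ for two smaller shapes. Each has more than $N_0$ lines, and together they have at most four lines more than before. In this case, repeat the procedure on both factors.

Give a factor with $s$ lines the value $(s-4)/(N_0-4)$. No step increases the total value, and every factor created by a split starts with value greater than $1$. So, there are $O(N^{1/4})$ steps. Each costs a factor $N^{O(1)}$ and changes the shape by $O(1)$. ∎

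The largest weights are governed by the function
$$\varphi(x,y)=x+y+(n-y)\log\frac{ex^2}{2(n-y)}+(m-x)\log\frac{ey^2}{2(m-x)}$$
on the triangle $x,y>0$, $x+y\le\min(m,n)/2$. Indeed, $\beta(k,n-\ell)\beta(\ell,m-k)\le e^{\varphi(k,\ell)}$.

**Lemma 7.** *The function $\varphi$ is strictly concave, and its maximum is attained at the unique solution $(\xi,\eta)$ of (1). We have $d_1,d_2=L+O(\log L)$, $\xi\sim2n/L$, $\eta\sim2m/L$ and*
$$\Phi:=e^{\varphi(\xi,\eta)}=e^{N+(m-\xi)(d_1+1)+(n-\eta)(d_2+1)}=N^Ne^{-O(N\log L)}.$$
*If $\mathcal C$ is the set of integer pairs with $|k-\xi|,|\ell-\eta|\le2N^{2/3}$, then*
$$\sum_{(k,\ell)\in\mathcal C}\beta(k,n-\ell)\beta(\ell,m-k)\sim\frac{2\Phi}{L^2}.\tag{5}$$

*Proof.* We have
$$-\varphi_{xx}=\frac{2(n-y)}{x^2}+\frac1{m-x},\qquad-\varphi_{yy}=\frac{2(m-x)}{y^2}+\frac1{n-y},\qquad-\varphi_{xy}=\frac2x+\frac2y.$$
The Hessian is negative definite since $(n-y)(m-x)\ge(x+y)^2$. Moreover,
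$$\varphi(x,y)=(N-x-y)L-2(n-y)\log\frac Nx-2(m-x)\log\frac Ny+O(N).$$
Comparison with $x=y=N/L$ shows that the maximum is $NL-O(N\log L)$. It also shows that the maximum is attained at an interior point with $x,y\ge N/L^{O(1)}$ and $x+y=o(N)$. The equations $\varphi_x=\varphi_y=0$ are (1), and the claims about $d_1,d_2,\xi,\eta,\Phi$ follow from them.

At distance $O(N^{2/3})$ from the maximum, we have uniformly
$$-\varphi_{xx}\sim\frac{L^2}{2n},\qquad-\varphi_{yy}\sim\frac{L^2}{2m},\qquad\varphi_{xy}=O\Big(\frac LN\Big).\tag{6}$$
By Stirling's formula, the summand in (5) is asymptotic to $e^{\varphi(k,\ell)}/(2\pi\sqrt{mn})$. The Laplace method gives $\sum_{\mathcal C}e^{\varphi}\sim4\pi\sqrt{mn}\,\Phi/L^2$. ∎

**Lemma 8.** *Let $\tau$ have shape $(m,n)+O(N^{1/4})$, and suppose that $\Omega(\tau)\ge\Phi e^{-N^{1/3}}$. For large $N$, we then have $a+b\le N^{1/3}$, there is exactly one piece of each kind, and $|v_1-\xi|,|w_1-\eta|\le N^{2/3}$.*

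*Proof.* With $\theta=v'/(v'+v'')$, we have
$$\frac{\beta(v',p')\beta(v'',p'')}{\beta(v'+v'',p'+p'')}=\binom{p'+p''}{p'}\theta^{2p'}(1-\theta)^{2p''}\le\theta^{p'}(1-\theta)^{p''}\le1.\tag{7}$$
Let $v,p,w,q$ be the sums of the $v_i,p_i,w_j,q_j$. By (7) and $N^p/p!\le e^N$,
$$\Omega(\tau)\le(KN_0)^{a+b}\beta(v,p)\beta(w,q)\le e^{O(N)}N^{N-(a+b)/4-v-w}\Big(\frac vN\Big)^{2p}\Big(\frac wN\Big)^{2q}.$$
Comparing with $\Phi$, we first obtain $a+b+v+w\le N/\sqrt L$. Thus $p\sim n$ and $q\sim m$, and a second comparison gives $v,w\ge N^{9/10}$.

Now change $p$ to $n-w=p+b+O(N^{1/4})$ and $q$ to $m-v=q+a+O(N^{1/4})$. Each increase by one multiplies $\beta$ by a number between $N^{4/5}/4$ and $N^2$. Therefore,
$$(KN_0)^{a+b}\beta(v,p)\beta(w,q)\le N^{O(N^{1/4})}e^{-2(a+b)}e^{\varphi(v,w)}.\tag{8}$$
This forces $a+b\le N^{1/3}$. By (6) and concavity, it also forces $|v-\xi|,|w-\eta|\le N^{2/3}$.

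If there are several graphic pieces, merge them into two groups $(v',p')$ and $(v'',p'')$ with $p''\ge p/2\ge v$. If $v'\ge N_0/2$, then $(1-\theta)^{p''}\le e^{-N_0/2}$. Otherwise, $p'\ge N_0/2$ and $\theta\le1/e$. In both cases, (7) improves the bound (8) on $\Omega(\tau)$ by a factor $e^{-N_0/2}$, a contradiction. The cographic pieces are treated in the same way. ∎

## 4. Asymptotic Analysis of the Blocks

In this section, we assume that
$$|k-\xi|\le3N^{2/3}\qquad\text{and}\qquad|p-(n-\eta)|\le3N^{2/3},$$
and all estimates are uniform in this range. By symmetry, they also hold near $(\eta,m-\xi)$, with $\xi,\eta$ and the indices $1,2$ interchanged.

Let $\sigma(G)$ be the number of nonterminal vertices of degree two in a terminal graph $G$. Put $\omega(G)=0$ if $G$ has a loop or a nonterminal vertex of degree one, and $\omega(G)=2^{-\sigma(G)}$ otherwise. For $1\le j\le t\le3$ and $v=k+j$, define
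$$g_{t,j}(k,p)=\frac1{k!\,p!\,(v-t)!}\sum_G\omega(G).$$
The sum runs over the terminal graphs with $v$ vertices, $t$ terminals and $k+p$ edges in which $k$ prescribed edges form a spanning forest with a terminal in each of its $j$ components. We abbreviate $g=g_{3,1}$.

**Lemma 9.** *For either case of Lemma 2 and given $t$, the normalized number of blocks with $k$ forest edges and $p$ further edges is at most $\sum_jg_{t,j}(k,p)$. Here, the elements of $\Delta$ are labeled.*

*Proof.* One of $M(G)$ and $M(G/T)$ is connected, and $G$ is not a cycle. Hence $\omega(G)>0$, and the edges of $G$ split into *threads*. These are maximal paths whose inner vertices are nonterminals of degree two, and each has distinct ends.

Permuting the edges within threads and renaming the nonterminals changes neither the block nor $\omega$. All resulting graphs are distinct. Indeed, replacing each thread by one edge gives a connected loopless graph, which has no nontrivial automorphism fixing vertex $1$ and all edges. So, the order along each thread and the renaming can be recovered.

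A thread with $h$ inner vertices has $(h+1)!\ge2^h$ orders. Thus, every block receives total weight at least $(v-t)!$. ∎

The weight $\omega$ has a very small mean, so we need the following estimate with relative error $o(1)$.

**Lemma 10.** *Throw $v\nu$ balls independently and uniformly into $v$ bins, where $\nu=\log v+O(\log\log v)$. Give a bin the value $0$, $1/2$ or $1$ if it holds no ball, one ball or more. Let $\Pi$ be the product of the values of all but $O(1)$ prescribed bins. Then*
$$\mathbb E\,\Pi\sim\exp\big(-ve^{-\nu}(1+\nu/2)\big).$$

*Proof.* We have
$$\mathbb E\,\Pi=\frac{[z^{v\nu}]\,e^{vz}\big(1-(1+z/2)e^{-z}\big)^{v-O(1)}}{[z^{v\nu}]\,e^{vz}}.$$
Use Cauchy's formula with $z=\nu e^{i\theta}$, and note that $ve^{-\nu}\le(\log v)^{O(1)}$. For $|\theta|\le v^{-1/3}$, the second factor in the numerator is uniformly asymptotic to the claimed expression. On this arc, the integral of $|e^{vz}z^{-v\nu}|$ has the same order as the denominator. For the other $\theta\in[-\pi,\pi]$,
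$$e^{-\nu}|e^z-1-z/2|\le e^{-\nu(1-\cos\theta)}+(1+\nu/2)e^{-\nu}\le1-v^{-2/3}.$$
So, they contribute $O(\exp(-v^{1/3}/2))$ to the quotient, which is negligible. ∎

**Proposition 1.** *Put $\gamma_1=e^{1+d_1/2}\kappa_1\sqrt{\xi/(2\pi)}$. Then*
$$g(k,p)\sim\gamma_1\,\beta(k,p),$$
*and $g_{t,j}(k,p)=O(g(k,p)/L)$ for $(t,j)\ne(3,1)$.*

*Proof.* A forest with $j$ prescribed roots has a Prüfer code consisting of $k-1$ arbitrary vertices followed by a root. Each nonroot $u$ occurs $\deg u-1$ times in it; see [9]. Encode the other edges by $p$ ordered pairs of vertices, and regard the $k-1+2p$ free letters as balls. Then $\omega=\Pi\cdot\mathbf 1_{\{\text{no loop}\}}$, where $\Pi$ omits the terminals. For uniformly random letters, we obtain
$$g_{t,j}(k,p)\le9\,\frac{v^{k-1}}{(v-t)!}\,\frac{(v^2/2)^p}{p!}\,\mathbb E\,\omega.\tag{9}$$
For $(t,j)=(3,1)$, this is an equality without the factor $9$.

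Here $\nu=d_1+1+O(L^2N^{-1/3})$. Therefore, Lemma 10 and (1) give $\mathbb E\,\Pi\sim\kappa_1=e^{-O(L^2)}$. We claim that
$$\mathbb E\,\omega\sim\kappa_1e^{-d_1/2}.\tag{10}$$

Let $D_u$ count the occurrences of $u$ in the $p$ pairs, and let $Q=\sum_uD_u(D_u-1)$. Outside an event of probability $O(e^{-L^3})$, we have $\max_u D_u\le L^3$ and $|Q-4p^2/v|\le N^{2/3}$. The first bound is a binomial tail estimate. The second follows from the bounded differences inequality after truncating each $D_u$ at $L^3$.

Condition on such values $D_u$ and on the Prüfer code. This fixes $\Pi$, and the pairs form a uniform pairing of $2p$ points lying in cells of sizes $D_u$. Let $P_i$ be the probability of exactly $i$ loops.

We use the switching of McKay and Wormald [8]. Choose an ordered loop $x_1x_2$ and two ordered nonloops $y_1z_1,y_2z_2$. Replace them by $x_1y_1,x_2y_2,z_1z_2$, provided that none of these is a loop. For $1\le i\le L^3$, a pairing with $i$ loops admits $2i(2p)^2(1+O(L^3/N))$ switchings. A pairing with $i-1$ loops admits $2pQ(1+O(L^6/N))$ inverse switchings, as one sees by choosing first $x_1,x_2$ and then $z_1z_2$. Hence,
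$$\frac{P_i}{P_{i-1}}=\frac{Q}{4pi}\big(1+O(L^6/N)\big).$$
The mean number of loops is $O(L)$, so $\sum_{i\le L^3}P_i\to1$. It follows that $P_0\sim e^{-Q/(4p)}\sim e^{-d_1/2}$, which proves (10).

For $v=k+1$, we have $v^{k-1}/(k-2)!\sim e^{k+1}\sqrt{k/(2\pi)}$ and $v^{2p}\sim k^{2p}e^{d_1}$. This gives the formula for $g$. Finally, (9) gives $g_{t,j}/g=O\big(k^{t-3}(e^{d_1}/k)^{j-1}\big)$, and $e^{d_1}/k=O(1/L)$ by (1). ∎

From now on, let $(t,j)=(3,1)$. For a vertex set $S$, write $\partial S$ for the set of its neighbors outside $S$. We call $G$ *good* if $\omega(G)>0$ and the following hold.

* **(G1)** If $1\le|S|\le v/2$ and $|\partial S|\le3$, then $S$ is a single vertex which lies on no parallel edges, and $S\cup\partial S$ contains no terminal.
* **(G2)** No two terminals are adjacent, and no three edges are parallel.
* **(G3)** The spanning subgraph formed by the $p$ nontree edges has at most $3L^3$ components.

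**Lemma 11.** *The good graphs contribute $(1-o(1))g(k,p)$ to $g(k,p)$.*

*Proof.* We use the random model of the preceding proof. By (1), $ve^{-2p/v}=\Theta(L)$. By (10), it is thus enough to show that
$$\mathbb E\big(\omega\,\mathbf 1_{\{G\text{ not good}\}}\big)=O\big(\kappa_1L^{40}/v+e^{-L^3}\big).\tag{11}$$

First, let $L^3\le s\le v/2$. The probability that the nontree edges join some $s$-set to at most three outside vertices is at most
$$v^3\binom vs\exp\Big(-\frac{2ps(v-s-3)}{v^2}\Big).$$
This is at most $v^3(O(L)/s)^s$ for $s\le v/L$, and at most $v^3(eLe^{-d_1/3})^s$ otherwise. The sum over $s$ is $O(e^{-L^3})$. This handles (G1) for large sets. It also handles (G3), by taking the union of the $\lceil L^3\rceil$ smallest components.

Next, fix $S$ with $1\le s=|S|\le L^3$ and a disjoint set $B$ with $|B|=i\le3$. Consider the event that $\partial S=B$ and that exactly $h$ edges meet $S$, of which $f$ are tree edges. Note that $h\ge f\ge s$ and $h\ge i$.

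Condition on these $h$ edges. The $f$ tree edges partition the vertices outside $S$ into $v-f$ classes, and all nonsingleton classes lie in $B$. By the weighted Cayley formula [9], the completions to a tree have the degree generating function
$$\Big(\sum_{u\notin S}z_u\Big)^{v-f-2}\prod_{\text{classes }J}\ \sum_{u\in J}z_u .$$
This has two consequences. First, the probability that a given set of $f$ edges is the set of tree edges meeting $S$ is at most $3v^{-f}$. Second, outside $S\cup B$, the degrees minus one are the occupancy numbers of $v-f-2+2(p-h+f)$ uniform balls in $v-s$ bins. Hence, for $h\le L^4$, Lemma 10 shows that the conditional mean of $\omega$ is $O(\kappa_1)$.

The probability of the event is at most
$$\sum_{f\le h}3\Big(\frac{(s+3)^2}{v}\Big)^f\Big(\frac{2p(s+3)^2}{v^2}\Big)^{h-f}e^{-2ps/v}.$$
Summing over all $S$ and $B$ with $i,h$ fixed gives at most $v^i(L^{10}/v)^h$. If $S\cup B$ has to contain a terminal, we gain a further factor $O(L^3/v)$.

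In every other violation of (G1) with $\omega>0$, we have $h\ge i+1$. Indeed, either $S$ contains an edge, or it consists of at least two nonadjacent vertices of degree at least two, or it is a vertex lying on parallel edges. Thus, the terms with $h\le L^4$ contribute $O(\kappa_1L^{40}/v)$ to (11). The other terms contribute $O(e^{-L^4})$.

Finally, the expected number of edges between terminals and of triples of parallel edges is $O(L^3/v)$. Conditioning on the at most three edges involved again leaves $\omega$ with mean $O(\kappa_1)$, by the same formula with $S=\emptyset$. This proves (11). ∎

## 5. Asymptotic Analysis of $\mathrm{TU}_{m,n}$

Put $\gamma_2=e^{1+d_2/2}\kappa_2\sqrt{\eta/(2\pi)}$. By Proposition 1 and (5),
$$\Lambda:=\frac16\sum_{(k,\ell)\in\mathcal C}g(k,n-\ell)\,g(\ell,m-k)\sim\frac{\gamma_1\gamma_2\Phi}{3L^2}=\Phi e^{-O(L^2)}.\tag{12}$$
We will prove that $r(m,n)\sim\Lambda$, starting with the upper bound.

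**Proposition 2.** *We have $r(m,n)\le(1+o(1))\Lambda$.*

*Proof.* Apply Lemma 5 to $r(m,n)$. Reduced matrices which are graphic, are cographic or have at most four lines give patterns with at most one piece. By Lemma 8, they contribute $o(\Lambda)$.

By Lemma 1, every other reduced matrix has disjoint minimal sides $X$ and $Y$. Both have more than $N_0$ elements. The set $W$ of its remaining lines has $\lambda(W)\le4$. By Lemma 3(i), the matrix is determined up to $O(1)$ choices by $M_X$, $M_Y$ and the trace on $W$.

Classify these matrices by $(a,b)$, the shapes of $X,Y,W$ and the kinds of the two blocks. There are $N^{O(1)}$ classes. Bound the blocks as after (3), and the traces on $W$ by (4) and Lemma 6. Then, each class contributes at most $N^{O(N^{1/4})}\Omega(\tau)$, where $\tau$ consists of $(a,b)$, the two pieces given by $X$ and $Y$, and a pattern for $W$.

By Lemma 8, up to a total of $o(\Lambda)$, only the following classes remain. One block, say $M_X$, is graphic and $X$ has $k$ rows. The other block is cographic and $Y$ has $\ell$ columns. Moreover, $(k,\ell)\in\mathcal C$ and $a+b+|W|\le2N^{1/3}$.

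Let $a'$ and $b'$ be $a$ and $b$ increased by the numbers of rows and columns of $W$. By Lemmas 4 and 9 and Proposition 1, the classes with given $k,\ell,a',b'$ contribute
$$O\big((2KN_0)^{a'+b'}\big)\,\gamma_1\gamma_2\,\beta(k,n-\ell-b')\,\beta(\ell,m-k-a').$$
Here, lowering the second argument of $\beta$ by one multiplies it by $O(L^2/N)$. So, all classes with $a'+b'\ge1$ together contribute $O(L^2N^{-1/4}\Lambda)$.

If $a'=b'=0$, the matroid is determined by the two blocks with $\Delta$ labeled. By Lemma 9 and Proposition 1, the cases $t\le2$ contribute $o(\Lambda)$. For $t=3$, the normalized number of pairs of blocks is at most $(6+o(1))\Lambda$. Since $X$ spans the three distinct vectors of $\Delta$, their six labelings give six distinct pairs for each matroid. This proves the claim. ∎

For the lower bound, we need to recover good graphs from their 3-sum.

**Lemma 12.** *Let $G$ be a good graph with edge set $X$.*

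*(i) $G$ is 2-connected. Each of $M(G^\triangle)$ and $M(G^{\mathsf Y})$ arises from at most $(v-3)!/\omega(G)$ good graphs, and these all have the same weight.*

*(ii) If $U\subsetneq X$ and $|U|\ge|X|/2$, then $\lambda(U)\ge3$ in $M(G^\triangle)$.*

*Proof.* (i) By (G1), the vertices of degree two are pairwise nonadjacent nonterminals with two distinct neighbors each. Suppressing them gives a loopless graph $\hat G$.

A separation of $\hat G$ by at most two vertices would extend to $G$. By (G1), its smaller part would be a single vertex of degree two, although it contains a vertex of $\hat G$. Thus $\hat G$ is 3-connected, and so are $\hat G^\triangle$ and $\hat G^{\mathsf Y}$.

Consequently, $G$ is 2-connected, and its threads with two edges are exactly the series pairs of either matroid. By (F4), the matroid determines $G$ up to the order within these pairs and the names of the nonterminals.

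(ii) Suppose that $\lambda(U)\le2$. Form a bipartite multigraph $\Gamma$ whose nodes are the components of the two subgraphs of $G^\triangle$ formed by $U$ and by its complement. Each vertex shared by two components gives an edge of $\Gamma$. By the rank formula for graphic matroids, $\lambda(U)$ is the cycle rank of $\Gamma$. Also, $\Gamma$ is connected and has no bridge, since $G^\triangle$ is 2-connected.

Some component $H$ of $U$ has at least five vertices, since otherwise (G2) gives $|U|\le3v<|X|/2$. Let $H'$ be the component which contains $\Delta$ in the subgraph formed by the edges outside $H$. Put $B=V(H)\cap V(H')$. In $\Gamma$, the node $H$ is joined by $|B|$ edges to the connected set of nodes which make up $H'$. Hence $|B|\le3$.

The set $B$ separates $S=V(H')\setminus B$ from a set with at least two vertices. If $S\ne\emptyset$, then (G1) shows that $S$ is a single vertex which is neither a terminal nor adjacent to one. This is impossible, since $S\cup B$ contains all three terminals.

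Therefore, $V(H')=B=T$, and (G2) gives $H'=\Delta$. The three edges of $\Gamma$ between $H$ and $\Delta$ already have cycle rank two. As $\Gamma$ has no bridge, it has no further edges. So $U=X$, a contradiction. ∎

**Proposition 3.** *There are at least $(1-o(1))\,m!\,n!\,\Lambda$ signable $m\times n$ matrices with a connected matroid.*

*Proof.* Let $(k,\ell)\in\mathcal C$. Choose a set $X$ of $k$ rows and $n-\ell$ columns, and let $Y=E\setminus X$. Choose a good graph $G$ on $X$ with tree $X\cap R$, and a good graph $H$ on $Y$ with tree $Y\setminus R$.

In both $M(G^\triangle)$ and $M^*(H^{\mathsf Y})$, the set $\Delta$ is a circuit spanned by the other elements. Represent these matroids in spaces which meet in $\langle\Delta\rangle$, and delete $\Delta$. The resulting 3-sum $M$ is regular by (F1), and $\lambda(X)=2$. Since $X\cap R$ is a basis of $M|X=M(G)$ and $Y\cap R$ is a basis of $M/X=M^*(H)$, the set $R$ is a basis of $M$. Both minors are connected and $\lambda(X)\ne0$, so $M$ is connected.

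We claim that $M$ determines $X$. Suppose that $M$ also arises from $X',Y'$. By submodularity,
$$\lambda(X\cap X')+\lambda(Y\cap Y')\le4.$$
The set $X\cap X'$ contains all but $O(N/L)$ elements of each of $X$ and $X'$. Moreover, $M$ and $M(G^\triangle)$ have the same trace on $X$. So, if $\lambda(X\cap X')\le2$, Lemma 12(ii) gives $X=X\cap X'=X'$. Otherwise, $\lambda(Y\cap Y')\le2$. Then the same argument applies to $M^*$, whose trace on $Y$ is that of $M(H^\triangle)$.

Thus, $M$ determines the two blocks up to the six labelings of $\Delta$. By Lemmas 11 and 12(i), the number of matroids obtained for given $(k,\ell)$ is at least
$$\frac{1-o(1)}{6}\,m!\,n!\,g(k,n-\ell)\,g(\ell,m-k).\tag{13}$$
Summing over $\mathcal C$ completes the proof. ∎

*Proof of Theorem 2.* By (2) and Propositions 2 and 3,
$$\mathrm{TU}_{m,n}\sim2^{N-1}m!\,n!\,\Lambda.\tag{14}$$
Now insert (12), the value of $\Phi$ from Lemma 7, and
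$$m!\,n!\sim2\pi\sqrt{mn}\,m^mn^ne^{-N},\qquad\gamma_1\gamma_2\sim\frac{e^2\sqrt{mn}}{\pi L}\,e^{(d_1+d_2)/2}\kappa_1\kappa_2.$$
This gives the stated formula. ∎

*Proof of Theorem 1.* For $m=n$, uniqueness in (1) gives $\xi=\eta=2n/(d+2)$ and $d_1=d_2=d\sim L$. Then $\kappa_1\kappa_2=e^{-d(d+3)}$, and the first formula follows from Theorem 2. For the second, note that
$$\exp\Big(\frac{d(d+1)}{d+2}\Big)\sim e^{d-1}\sim\frac{2n}{e^2\log^2n}.\qquad∎$$

## 6. The Structure and Rank of a Random Matrix

*Proof of Theorem 3.* By (2), (3) and Lemma 8, network matrices and their transposes form a vanishing fraction of all totally unimodular matrices.

By (14), with probability $1-o(1)$, the support of $A$ is one of the matrices constructed in Proposition 3. In that construction, the rows in $X$ span $X$, which gives the zero block. The diagonal blocks have matroids $M(G)$ and $M^*(H)$, so $A_1$ and $A_2^T$ are network matrices. The remaining block has rank $\lambda(X)=2$ over $\mathbb F_2$, and a totally unimodular matrix has the same rank over $\mathbb R$ as over $\mathbb F_2$.

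By (13) and (14), each $(k,\ell)\in\mathcal C$ occurs with probability at least
$$(1-o(1))\,\frac{g(k,n-\ell)\,g(\ell,m-k)}{6\Lambda},$$
uniformly in $k$ and $\ell$. These lower bounds add up to $1-o(1)$. Hence, the law of $(k,\ell)$ is within total variation distance $o(1)$ of the law on $\mathcal C$ proportional to $e^{\varphi(k,\ell)}$. The normal limit now follows from (6). ∎

*Proof of Corollary 1.* In the above decomposition, $k$ rows and $\ell$ columns cover all nonzero entries. Thus $\operatorname{rk}A\le k+\ell$.

On the other hand, $\operatorname{rk}A\ge\operatorname{rk}A_1+\operatorname{rk}A_2$. These are the ranks of the sets of nontree edges in $M(G)$ and $M(H)$. By (G3), they are at least $k-3L^3$ and $\ell-3L^3$. So $\operatorname{rk}A=k+\ell+O(L^3)$ with probability tending to $1$, and Theorem 3 gives the result. ∎

## 7. Conclusion

We have counted totally unimodular matrices of bounded aspect ratio up to a factor $1+o(1)$. Although Seymour's theorem allows arbitrarily complicated decompositions, almost every such matrix needs only one 3-sum. Three questions remain.

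First, our results do not cover the range $m=o(n)$. The graphic block uses about $2n/\log n$ rows, so one may expect the cographic block to disappear when $m$ falls to this size. It would be interesting to locate this transition.

Second, Remark 1(b) determines the number of totally unimodular $0/1$ matrices only up to an exponential factor. A first-order result would require counting the supports for which the all-positive signing is totally unimodular.

Finally, the main error terms in our proof decrease only like negative powers of $\log N$. A more accurate formula would have to include the blocks with $j=2$ and $j=3$ from Proposition 1.

## References

[1] E. A. Bender and L. B. Richmond, An asymptotic expansion for the coefficients of some power series II: Lagrange inversion, *Discrete Math.* 50 (1984).

[2] T. Brylawski, Modular constructions for combinatorial geometries, *Trans. Amer. Math. Soc.* 203 (1975).

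[3] P. Cameron, T. Prellberg and D. Stark, Asymptotic enumeration of 2-covers and line graphs, *Discrete Math.* 310 (2010).

[4] P. Camion, *Matrices totalement unimodulaires et problèmes combinatoires*, thesis, Université Libre de Bruxelles, 1963.

[5] M. Fuchs, G.-R. Yu and L. Zhang, Asymptotic enumeration and distributional properties of galled networks, *J. Combin. Theory Ser. A* 189 (2022); arXiv:2010.13324.

[6] I. Heller, On linear systems with integral valued solutions, *Pacific J. Math.* 7 (1957).

[7] A. J. Hoffman and J. B. Kruskal, Integral boundary points of convex polyhedra, in *Linear Inequalities and Related Systems*, Princeton University Press, 1956.

[8] B. D. McKay and N. C. Wormald, Uniform generation of random regular graphs of moderate degree, *J. Algorithms* 11 (1990).

[9] J. W. Moon, *Counting Labelled Trees*, Canadian Mathematical Monographs 1, 1970.

[10] J. Oxley, *Matroid Theory*, second edition, Oxford University Press, 2011.

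[11] R. A. Pendavingh and J. G. van der Pol, Counting matroids in minor-closed classes, *J. Combin. Theory Ser. B* 111 (2015); arXiv:1302.1315.

[12] A. Schrijver, *Theory of Linear and Integer Programming*, Wiley, 1986.

[13] P. D. Seymour, Decomposition of regular matroids, *J. Combin. Theory Ser. B* 28 (1980).
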